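# Ulam's floating body problem away from density 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct centrally symmetric, real-analytic convex bodies, other than balls, that float in equilibrium in every orientation. The densities obtained form a set of positive measure in every subinterval of $(0,1)$. The same construction answers the Barker–Larman problem negatively for $d=3$ and for all $d\geq5$.

## 1. Introduction

A convex body $K\subset\mathbb R^d$ *floats in equilibrium in every orientation with density $\varrho$* if, for every half-space $H^+$ with $\operatorname{vol}(K\cap H^+)=\varrho\operatorname{vol}K$, the line through the centroids of $K$ and $K\cap H^+$ is perpendicular to $\partial H^+$. Ulam asked whether such a body must be a ball.

**Previous results.** Apart from the source paper, I cite the literature from memory.

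* In the plane there are counterexamples for $\varrho=1/2$ (Auerbach, 1938) and for other densities (Wegner, 2003).
* For $d\ge3$ and $\varrho=1/2$, a centrally symmetric solution is a ball (Schneider, 1970; Falconer, 1983; see also Florentin–Schütt–Werner–Zhang, 2022).
* For $\varrho=1/2$, Várkonyi (2013) found non-convex examples in $\mathbb R^3$. Ryabogin (Ann. of Math., 2022, the source paper) found non-symmetric convex examples for all $d\ge3$.
* For $d=3$ and $\varrho\ne1/2$, Wegner (2008) found formal power series solutions, under an unproved hypothesis on common zeros of Legendre functions. He did not establish convergence.

To my knowledge, for $d\geq 3$ no convex counterexample was known at any density other than $1/2$, and no centrally symmetric one at any density.

Call a body *admissible* if it is an origin-symmetric convex body of revolution, has real-analytic boundary of positive curvature, and **is not a ball**.

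**Theorem 1.** *Let $d\ge3$. Every open interval in $(0,1)$ contains a compact set of positive Lebesgue measure such that, for each $\varrho$ in this set, some admissible body in $\mathbb R^d$ floats in equilibrium in every orientation with density $\varrho$.*

Barker and Larman (2001) asked whether a convex body is determined by the volumes of its sections by the hyperplanes tangent to a fixed interior sphere. The answer is yes among polytopes (Yaskin, 2011). A concentric ball is determined if both the section volumes and the cap volumes are given (Kurusa–Ódor, 2015). We show that neither datum suffices alone. Let $\mathbb B$ be the unit ball.

**Theorem 2.** *Let $d\ge3$.*

*(a) If $d\ne4$, every open interval in $(0,1)$ contains a compact set of positive measure of radii $t$ with the following property. Some admissible $K$ contains $t\mathbb B$ in its interior and satisfies $\operatorname{vol}_{d-1}(K\cap H)=\operatorname{vol}_{d-1}(\mathbb B\cap H)$ for every hyperplane $H$ tangent to $t\mathbb B$.*

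*(b) For every $d\ge3$, the same holds with cap volumes in place of section volumes. In particular, a body whose convex floating body is a ball need not be a ball.*

I do not decide whether every density occurs in Theorem 1, nor the case $d=4$ of Theorem 2(a).

**Method.** At density $1/2$ all odd perturbations of the ball solve the linearized problem. At other densities this freedom disappears and small divisors arise. Like Wegner, we bifurcate from a zero of a Gegenbauer polynomial. We parametrize the meridian so that the water lines join the points with parameters $s-\omega$ and $s+\omega$. An exact kernel formula (Lemma 2) then lets us diagonalize the linearized operator up to a smoothing error.

We conclude by Newton's method with an approximate inverse, following Kolmogorov, Moser and Zehnder. The strategy of diagonalizing up to a smoothing error comes from the work of Iooss, Plotnikov and Toland on standing waves.

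Besides classical facts on Gegenbauer polynomials, we use two theorems.

* **Baker** (*Transcendental Number Theory*, Theorem 3.1). If $z$ is algebraic, $|z|=1$, and $z$ is not a root of unity, then $|z^j-1|\ge cj^{-C}$ for some $c,C>0$ and all $j\ge1$.
* **Bilu** (Duke Math. J., 1997). If a sequence of algebraic numbers has degrees tending to infinity and absolute logarithmic heights tending to zero, then their Galois conjugates equidistribute on the unit circle.

## 2. Formulation and spherical multipliers

Fix $d\geq 3$ and $k\in\{1,0,-1\}$ with $(d,k)\ne(4,-1)$. The values $k=1,0,-1$ will give Theorems 1, 2(b) and 2(a), respectively. Put
$$\nu=(d-2)/2,\qquad \lambda=\nu+k+1 .$$
Let $\chi_j(y)=y_+^j/j!$ for $j\ge0$, and let $\chi_{-1}$ be the Dirac mass. Thus $\chi_{j+1}'=\chi_j$ and $y\chi_j=(j+1)\chi_{j+1}$. For a unit vector $\xi$ define
$$W_j(K;\xi,h)=\int_K\chi_j(x\cdot\xi-h)\,dx .$$
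Then $W_{-1}$ is a section volume and $W_0$ is a cap volume. Set
$$(A,B)=(W_0,\;W_1+hW_0)\ \text{ if }k=1,\qquad (A,B)=(h,\;W_k)\ \text{ if }k\le0 .$$
We seek a body and a family of hyperplanes, one for each normal direction, on which $A$ and $B$ are both constant.

For $k=1$, moving the hyperplane with $K$ fixed gives
$$dB-h\,dA=\mathbf m\cdot d\xi,\qquad \mathbf m=\int_{K\cap\{x\cdot\xi\ge h\}}x\,dx. \tag{1}$$
So constancy of $A$ and $B$ forces $\mathbf m\parallel\xi$. For an origin-symmetric body this is the equilibrium condition.

We identify zonal functions on $S^{d-1}$ with even $2\pi$-periodic functions of the polar angle. Let $P_\ell(\phi)=C^\nu_\ell(\cos\phi)/C_\ell^\nu(1)$ and
$$R_j^tu(\xi)=\int_{S^{d-1}}\chi_j(x\cdot\xi-t)u(x)\,dx,\qquad 0<t<1.$$
By the Funk–Hecke and Rodrigues formulas, $R^t_jP_\ell=\mu_\ell^j(t)P_\ell$, where $\mu_0^j>0$, $\mu_\ell^{j+1}(t)=\int_t^1\mu^j_\ell$, and
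$$\mu_\ell^j(t)=c_j(1-t^2)^{\nu+j+1/2}\,\frac{C^{\nu+j+1}_{\ell-j-1}(t)}{C^{\nu+j+1}_{\ell-j-1}(1)}\qquad(\ell\ge j+1),\quad c_j>0. \tag{2}$$

Write $\mu_\ell=\mu_\ell^k$. We use the classical estimates in Szegő's *Orthogonal Polynomials*, Theorems 7.32.2 and 8.21.8, together with $(C_n^\lambda)'=2\lambda C_{n-1}^{\lambda+1}$. They give
$$|\mu_\ell^{j+i}(t)|\le \frac{C_j}{i!}(1+\ell)^{-\nu-j-1}\qquad(i,j\ge0), \tag{3}$$
where the case $i>0$ follows from $i=0$ by integration. Locally uniformly in $t\in(0,1)$, (3) also holds for $j=-1$, $i=0$, and each $t$-derivative costs at most a fixed power of $\ell$. They also give, locally uniformly in $\omega\in(0,\pi/2)$,
$$\mu_\ell(\cos\omega)=c(\omega)\ell^{-\lambda}\Big[\cos\big((\ell+\nu)\omega-\tfrac{\lambda\pi}2\big)+e_\ell(\omega)\Big],\qquad e_\ell=O(\ell^{-1}),\quad e_\ell'=O(1), \tag{4}$$
with $c(\omega)$ smooth and positive.

Recall that
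$$C_n^\nu(\cos\phi)=\sum_{j=0}^n\frac{(\nu)_j(\nu)_{n-j}}{j!\,(n-j)!}e^{i(n-2j)\phi}. \tag{5}$$
By Dougall's formula (Andrews–Askey–Roy, *Special Functions*, Theorem 6.8.2), $P_\ell P_{\ell'}$ is a convex combination of the $P_j$ with $|\ell-\ell'|\le j\le\ell+\ell'$.

Given $\ell_0=2r$, let $g_\ell$ be the coefficient of $P_\ell$ in $P_{\ell_0}P_\ell$, and let $g_\infty>0$ be the mean of $P_{\ell_0}$ over $[0,2\pi]$. For $\ell\ge\ell_0$, Dougall's formula and (5) give
$$\frac{g_\ell}{g_\infty}=\frac{\ell+\nu}{\ell+r+\nu}\,\frac{\Gamma(\ell-r+\nu)\Gamma(\ell+r+2\nu)\Gamma(\ell+1)}{\Gamma(\ell-r+1)\Gamma(\ell+r+\nu)\Gamma(\ell+2\nu)}=\Big(1-\frac{r^2}{\ell^2}\Big)^{\nu-1}\big(1+O(r^{-1})\big).$$
Since $\nu\ge1/2$ and $\sqrt3/2>2/3$, for large $\ell_0$ we have
$$g_\ell\ge\tfrac23g_{\ell_0}>0\qquad(\ell_0\le\ell\le\infty). \tag{6}$$

## 3. Choice of the bifurcation point

The next lemma replaces Wegner's hypothesis on common zeros.

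**Lemma 1.** *Every open interval in $(0,1)$ contains points $t_*=\cos\omega_*$ with the following properties.*

*(i) The set $\mathcal N=\{\ell\text{ even}:\mu_\ell(t_*)=0\}$ is nonempty, and distinct elements of it differ by more than $\ell_0:=\min\mathcal N$.*

*(ii) The number $e^{2i\omega_*}$ is algebraic and is not a root of unity.*

*Moreover, $\ell_0$ can be taken arbitrarily large.*

*Proof.* By (2), we must study zeros of $C_n^\lambda$ with $n\equiv k+1\pmod 2$. The corresponding index is $n+k+1$. Let $p$ be a large prime.

**Odd $d$.** Here $2\lambda$ is odd. Choose $n$ of the required parity with $2\lambda+2\lceil n/2\rceil=p$. In
$$C_n^\lambda(t)=\sum_{j\le n/2}(-1)^j\frac{(\lambda)_{n-j}}{j!\,(n-2j)!}(2t)^{n-2j},$$
the lowest coefficient is a $p$-adic unit, and the other displayed coefficients have valuation one. By Eisenstein's criterion for the reversed polynomial (as in Holt's work on Legendre polynomials), every nonzero root $t_*$ has degree $2\lfloor n/2\rfloor$, and $2t_*$ is not an algebraic integer. This proves (ii) and shows that $\ell_0=n+k+1$. These roots become dense as $p\to\infty$.

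The monic Gegenbauer polynomials satisfy $q_{j+1}=tq_j-\beta_jq_{j-1}$, where
$$\beta_j=\frac14\Big(1-\frac{\lambda(\lambda-1)}{(j+\lambda)(j+\lambda-1)}\Big)>0.$$
Suppose $q_m(t_*)=q_{m+r}(t_*)=0$ with $r>0$ even. Since $q_{m+1}(t_*)\neq0$, the recurrence gives $S(t_*)=0$, where $S$ is the characteristic polynomial of the Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{\beta_{m+2}},\dots,\sqrt{\beta_{m+r-1}}$.

The polynomial $S$ is rational and odd, of degree $r-1$. Hence $r\ge2\lfloor n/2\rfloor+2$. For $k=-1$ this gives $r>\ell_0$.

For $k\ge0$ it gives $r\ge\ell_0$. If equality holds, then $S$ and $q_n$ have the same nonzero roots. Comparing the sums of their squares gives
$$\sum_{j=m+2}^{m+\ell_0-1}\beta_j=\sum_{j=1}^{n-1}\beta_j .$$
This is impossible, because $\ell_0-2\ge n-1$ and $\beta_j$ is strictly increasing when $\lambda>1$.

**Even $d$.** Now $\lambda\ge2$ is an integer. Put $b(j)=(j+1)\cdots(j+\lambda-1)/(\lambda-1)!$. By (5), $C_m^\lambda(\cos\omega)=0$ exactly when $e^{2i\omega}$ is a root of
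$$f_m(z)=\sum_{j=0}^mb(j)b(m-j)z^j.$$
All complex roots of $f_m$ lie on the unit circle.

Choose $n$ of the required parity with $n+\lambda-1\in\{p,2p\}$. The constant coefficient of $f_n$ has $p$-adic valuation one, and the linear coefficient is a unit. By Hensel's lemma, $f_n$ has a root $z_0\in p\mathbb Z_p$. It is not a root of unity, and its height satisfies
$$\mathsf h\ge\frac{\log p}{\deg z_0}\ge\frac{\log p}{2p}.$$

Since $b(j)b(m-j)$ is a polynomial in $j$ of degree $2\lambda-2$, we have
$$(1-z)^{2\lambda-1}f_m=U_m-z^{m+1}V_m,\qquad U_m=(1-z)^{2\lambda-1}\sum_{j\ge0}b(j)b(m-j)z^j .$$
Here $U_m,V_m\in\mathbb Z[z]$ have bounded degree and coefficients of size at most $(m+2)^C$. Taking heights in $z_0^{m+1}=U_m(z_0)/V_m(z_0)$ gives
$$f_m(z_0)=0,\quad U_m(z_0)\ne0\quad\Longrightarrow\quad (m+1)\mathsf h\le C\big(\mathsf h+\log(m+2)\big). \tag{7}$$

The series in the definition of $U_m$ is a rational function whose expansion at infinity is $-\sum_{j<0}b(j)b(m-j)z^j$. So the leading coefficient of $U_n$ is $\pm b(n+\lambda)$, a $p$-adic unit, and therefore $U_n(1/z_0)\ne0$. The numbers $z_0$ and $1/z_0$ are conjugate, because the complex conjugates of $z_0$ over $\mathbb Q$ lie on the unit circle. Thus $U_n(z_0)\ne0$, and (7) gives
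$$\mathsf h\le C\frac{\log p}{p},\qquad \deg z_0\ge p/C.$$
In particular $U_m(z_0)\ne0$ for every $m$. By (7) again, $f_m(z_0)=0$ forces $m\le Cp$.

On the other hand, $f_m(z_0)=0$ implies
$$b(m)+\lambda b(m-1)z_0\equiv0\pmod{p^2}.$$
So $p\mid m+i$ for some $1\le i\le\lambda-1$. If $i<\lambda-1$, then $p\mid b(m-1)$, hence $p^2\mid m+i$, contradicting $m\le Cp$. If $i=\lambda-1$, the congruence becomes $m+\lambda-1+\lambda mz_0\equiv0$. This determines $m$ modulo $p^2$, so $m=n$.

Thus $\mathcal N$ is a singleton for every conjugate $e^{2i\omega_*}$ of $z_0$. By Bilu's theorem these conjugates become dense as $p\to\infty$. ∎

Put $\zeta=1/W_{-1}(\mathbb B;t_*)$ if $k=1$, and $\zeta=0$ otherwise. **Fix $t_*$** as in Lemma 1, inside a prescribed compact subinterval of $(0,1)$, with $\ell_0$ so large that (6) holds and
$$T:=t_*+\zeta\mu_{\ell_0}'(t_*)\ne0 .$$
This is possible by (4), since $\lambda>1$ when $k=1$. Baker's theorem, (4), and the simplicity of Gegenbauer zeros give
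$$|\sin j\omega_*|\ge c_0j^{-C_0}\quad(j\ge1),\qquad |\mu_\ell'(t_*)|\ge c\,\ell^{1-\lambda}\quad(\ell\in\mathcal N). \tag{8}$$
From now on constants may depend on $t_*$.

## 4. The chord equation

For $\omega$ near $\omega_*$, write $t=\cos\omega$ and $R_j=R_j^t$.

### Norms and amplitudes

For $\sigma\in[\frac12,1]$ and $m\ge0$ put
$$\|f\|_{\sigma,m}=\sum_j|\hat f(j)|e^{\sigma|j|}(1+|j|)^m,\qquad \Big|\sum_\ell u_\ell P_\ell\Big|_{\sigma,m}=\sum_\ell|u_\ell|e^{\sigma\ell}(1+\ell)^m .$$
The first norm is used for periodic functions of one or two variables, with $|j|=|j_1|+|j_2|$ in the second case. Both norms are submultiplicative, the second by Dougall's formula. For even $u$, (5) and orthogonality give
$$\|u\|_{\sigma,m}\le|u|_{\sigma,m}\le C\|u\|_{\sigma,m+d}.$$
All estimates below are uniform in $\sigma$.

An operator *gains $r$* if it is bounded from $|\cdot|_{\sigma,m}$ to $|\cdot|_{\sigma,m+r}$. By (3), $R_j$ gains $\nu+j+1$.

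An *amplitude* is a function $p(s,\phi)$ that is even in each variable. Let $p\star R_j$ be the operator whose kernel is that of $R_j$ multiplied by $p$, with $\phi$ the input variable and $s$ the output variable. Expanding $p$ in the functions $\cos j_1s\cos j_2\phi$ shows that $p\star R_j$ gains whatever $R_j$ gains. Its norm is at most $C\|p\|_{\sigma,M}$ times that of $R_j$, where $M$ depends on $m$ and on the gain.

Put
$$\bar y=\cos s\cos\phi-t,\qquad y_0=\bar y+z\sin s\sin\phi,\qquad Q=(\cos(\phi-s)-t)(\cos(\phi+s)-t).$$
Up to a factor independent of $j$, the kernel of $R_j$ is $\int_{-1}^1\chi_j(y_0)(1-z^2)^{\nu-1}dz$. Integration by parts gives
$$\sin^2\!s\,\sin^2\!\phi\int\chi_j(y_0)(1-z^2)^\nu dz=2\nu\int\chi_{j+1}(y_0)(y_0-\bar y)(1-z^2)^{\nu-1}dz .$$
Since $\sin^2\!s\,\sin^2\!\phi\,(1-z^2)=-Q+2\bar yy_0-y_0^2$, we obtain
$$Q\star R_j=2(\nu+j+1)\,\bar y\star R_{j+1}-(j+2)(2\nu+j+1)R_{j+2}. \tag{9}$$

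### The unknowns

We consider curves $\gamma=(\gamma_1,\gamma_2)$ near $\gamma_\circ=(\cos,\sin)$, with $\gamma_1$ even, $\gamma_2$ odd, and $\gamma(\phi+\pi)=-\gamma(\phi)$. The surface
$$X(\phi,\theta)=(\gamma_1(\phi),\gamma_2(\phi)\theta),\qquad \theta\in S^{d-2},$$
bounds an origin-symmetric body $K_\gamma$. This surface is analytic and positively curved, including at the poles, because $\gamma_1$ and $\gamma_2/\sin\phi$ are analytic functions of $\cos\phi$ close to those of the sphere.

Write the line through $\gamma(s-\omega)$ and $\gamma(s+\omega)$ as $x\cdot\xi(s)=h(s)$, where $\xi=(\cos\psi,\sin\psi)$ and $\psi(s)$ is close to $s$. Regard $\xi(s)$ as a vector in $\mathbb R^d$. Let $G(s)$ be the pair $(A,B)$ evaluated at $(K_\gamma;\xi(s),h(s))$. It is even and $\pi$-periodic. Our equation is
$$F(Z,\omega):=G-(a,b)=0,\qquad Z=(\gamma,a,b),\quad a,b\in\mathbb R.$$

Call a function depending on $(\gamma,\omega)$ *regular* if, for all $m$ and $r$, there are $M$ and $c>0$ such that it is a $C^r$ map with bounded derivatives from
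$$\{\|\gamma-\gamma_\circ\|_{\sigma,M}<c,\ |\omega-\omega_*|<c\}$$
into the space with norm $\|\cdot\|_{\sigma,m}$. For operators, use the operator norm from index $M$ to index $m$.

Regularity is preserved by products, derivatives, translations by $\pm\omega$, and restriction to $\phi=s+\omega$. It is preserved by powers and logarithms of functions close to a positive constant. In particular, $\xi$ and $h$ are regular.

It is also preserved by division by $\sin s$, $\sin\phi$, or $\cos(\phi\pm s)-t$, provided the numerator vanishes on the real zero set of the divisor. Indeed, up to a monomial and an exchange of variables, each divisor is a product of two factors $e^{i(\phi-\phi_0)}-1$ with $\phi_0\in\{0,\pi,\pm s\pm\omega\}$. The divided difference
$$f\mapsto\frac{f(s,\phi)-f(s,\phi_0)}{e^{i(\phi-\phi_0)}-1}$$
sends an exponential of degree $|j|$ to a sum of at most $|j|$ exponentials of degree at most $|j|$, with unimodular coefficients.

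An amplitude that vanishes on $\phi=s+\omega$ vanishes on all four circles $\phi=\pm s\pm\omega$. It is therefore divisible by $Q$.

### The kernel formula

For even $u$ define
$$L_ju(s)=\int_0^\pi\!\!\int_{S^{d-2}}\chi_j\big(X(\phi,\theta)\cdot\xi(s)-h(s)\big)\,u(\phi)\sin^{d-2}\!\phi\,d\theta\,d\phi .$$
For $j=-1$ this makes sense by transversality.

**Lemma 2.** *The operators $L_j$ and the function $G$ are regular. Moreover,*
$$L_k=p_0\star R_k+p_1\star R_{k+1}+\mathcal E_0 ,$$
*where $p_0,p_1$ are regular amplitudes, equal to $1$ and $0$ when $\gamma=\gamma_\circ$, and $\mathcal E_0$ gains $\lambda+2$ with norm $O(\|\gamma-\gamma_\circ\|_{\sigma,M})$ for some $M=M(m)$.*

*Proof.* By the definition of the chords,
$$\gamma(\phi)\cdot\xi(s)-h(s)=E(s,\phi)\,(\cos(\phi-s)-t).$$
Here $E$ is regular, $E(-s,-\phi)=E(s,\phi)$, and $E=1$ when $\gamma=\gamma_\circ$. Put $N_\pm=1/E(s,\pm\phi)$. Replace the first coordinate $\theta_1$ of $\theta$ by the variable $z\in[-1,1]$ defined by
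$$1\pm\theta_1=\frac{(1\pm z)N_\pm}{D},\qquad D=\frac{1+z}2N_++\frac{1-z}2N_- .$$
Then
$$X\cdot\xi-h=\frac{y_0}D,\qquad (1-\theta_1^2)^{\nu-1}d\theta_1=(N_+N_-)^\nu D^{-2\nu}(1-z^2)^{\nu-1}dz .$$
We can write $D=D_0+D_1y_0$, where
$$D_1=\frac{N_+-N_-}{2\sin s\sin\phi},\qquad D_0=\frac{N_++N_-}2-D_1\bar y .$$
These are regular amplitudes, because $N_+-N_-$ is odd in each variable. The homogeneity of $\chi_j$ and the binomial series now give
$$L_j=\sum_{i\ge0}\Big[(j+1)_i\binom{-2\nu-j}{i}(N_+N_-)^\nu D_0^{-2\nu-j-i}D_1^i\Big]\star R_{j+i}.$$
Since $D_1=O(\gamma-\gamma_\circ)$, (3) shows that this series converges geometrically, together with any fixed number of derivatives. It also shows that the terms with $i\ge2$ together gain $\nu+j+3$, with the stated bound.

Finally put $J=(\gamma_2/\sin\phi)^{d-2}$ and $\varsigma=-\gamma_1'/\gamma_2$. The divergence theorem for the field $\xi\,\chi_{j+1}(x\cdot\xi-h)$ gives
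$$W_j=\xi_1L_{j+1}\big[J(\gamma_2'-\varsigma\gamma_1)\big]+hL_{j+1}[J\varsigma]+(j+2)L_{j+2}[J\varsigma].$$
So $G$ is regular. ∎

### The linearization

Write a variation of $\gamma$ as
$$\dot\gamma=u\,\mathbf n+w\gamma',\qquad \mathbf n=\frac{\gamma}{J\det(\gamma,\gamma')},$$
with $u$ even, $w$ odd, and both $\pi$-periodic. With the hyperplane held fixed, $W_j$ varies by $L_ju$. So $(A,B)$ varies by $(\mathcal Au,\mathcal Bu)$, where $(\mathcal A,\mathcal B)=(L_0,L_1+hL_0)$ for $k=1$ and $(\mathcal A,\mathcal B)=(0,L_k)$ for $k\le0$.

To first order, the line moves as if the endpoints of the chord slid along the old curve by the parameter increments
$$w^\pm(s)=\frac{\xi(s)\cdot\dot\gamma(s\pm\omega)}{\xi(s)\cdot\gamma'(s\pm\omega)} .$$
Define $\nabla_\omega w=\frac12\big(w(s+\omega)-w(s-\omega)\big)$, so that
$$\nabla_\omega\sin js=\sin j\omega\,\cos js.$$
Then $\frac12(w^+-w^-)=\nabla_\omega w+\mathcal Cu$, where $\mathcal C$ is a regular operator on even $\pi$-periodic functions. With subscripts denoting partial derivatives, the chain rule gives
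$$G_\gamma\dot\gamma=(\mathcal Au,\mathcal Bu)+(\nabla_\omega w+\mathcal Cu)\,G_\omega+\tfrac12(w^++w^-)\,G_s . \tag{10}$$

At $\gamma_\circ$, the function $A_\omega$ is a nonzero constant. Put $q=h$ if $k=1$, and $q=B_\omega/A_\omega$ if $k\le0$. Using (1), we get
$$\mathcal B-q\mathcal A=L_k,\qquad B_\omega-qA_\omega=\begin{cases}(\psi_\omega/\psi_s)(B_s-hA_s),&k=1,\\0,&k\le0.\end{cases} \tag{11}$$

## 5. An approximate solution

Write $P=P_{\ell_0}$.

**Lemma 3.** *Near $\omega_*$ there are a smooth coordinate $\eta=\eta(\omega)$ with $\eta(\omega_*)=0$, and a family $Z^0(\omega)=(\gamma^0,a^0,b^0)$ that is smooth in every norm $\|\cdot\|_{1,m}$ and has $\gamma^0=\gamma_\circ$ at $\omega_*$, such that:*

*(a) $F(Z^0(\omega),\omega)=O(\eta^3)$.*

*(b) The radial function of $K_{\gamma^0}$ is $1+\eta P+O(\eta^2)$, and $(a^0,b^0)=(A,B)(\mathbb B;t_*+\tau_1\eta)$ with $\tau_1\ne0$.*

*(c) For fixed $\ell,\ell'\in\mathcal N$, the coefficient of $P_{\ell'}$ in $L_kP_\ell$ at $(\gamma^0,\omega)$ is $\eta\,d_\ell\,\delta_{\ell\ell'}+O(\eta^2)$. Here $|d_\ell|\ge c\,\ell^{1-\lambda}$, with $c>0$ independent of $\ell$.*

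*Proof.* **The body.** Let $K^v$ have radial function $1+v$, where $v$ is small and lies in a finite-dimensional space of smooth zonal functions. By transversality, $W_j(K^v;\xi,h)$ is smooth in all its arguments for $h$ near $t_*$. The integral of $W_j(K^v;\cdot,h)-W_j(\mathbb B;h)$ against $P_\ell$ equals
$$\int_{S^{d-1}}P_\ell(x)\int_1^{1+v(x)}r^{d-1+j}\mu_\ell^j(h/r)\,dr\,dx .$$
Hence
$$W_j(K^v;\cdot,h)=W_j(\mathbb B;h)+R_j^hv+\tfrac12\big[(d-1+j)R_j^h-h\,\partial_hR_j^h\big](v^2)+O(|v|^3).$$

Define $h(\xi)$ by $A(K^v;\xi,h)=A(\mathbb B;t_*+\tau)$, and put
$$\Phi(v,\tau)=B(K^v;\xi,h(\xi))-B(\mathbb B;t_*+\tau).$$
Let $R$ and $R'$ denote $R_k^h$ and $\partial_hR_k^h$ at $h=t_*$. Writing $O_n$ for terms of order $n$ in $(v,\tau)$, we obtain
$$h=t_*+\tau-\zeta R'v+O_2, \tag{12}$$
$$\Phi=R\Big(v+\frac{d-1+k}2v^2\Big)+R'\Big(\tau v-\frac{t_*}2v^2\Big)-\frac\zeta2(R'v)^2+O_3. \tag{13}$$
For $k=1$ we used $R'=-R_0^{t_*}$. In that case the displacement $h_1=-\zeta R'v$ contributes $h_1R'v+h_1^2/(2\zeta)$, which is the last quadratic term of (13).

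Take $v=\eta P+\eta^2v_2$ and $\tau=\tau_1\eta$. The term of order $\eta$ in (13) vanishes. The term of order $\eta^2$ is $Rv_2$ plus a combination of the $P_\ell$ with even $\ell\le2\ell_0$. Its $P_{\ell_0}$-coefficient is
$$\mu_{\ell_0}'(t_*)\big(\tau_1-\tfrac12Tg_{\ell_0}\big).$$
Choose $\tau_1=\frac12Tg_{\ell_0}\neq0$. By Lemma 1, $\ell_0$ is the only element of $\mathcal N$ in $[0,2\ell_0]$. So we can choose an even, $\pi$-periodic trigonometric polynomial $v_2$ for which $\Phi=O(\eta^3)$.

**The parametrization.** Let $\gamma^0(\phi)$ be the point of the meridian of $K^v$ with polar angle $\phi+\eta w_1(\phi)+\eta^2w_2(\phi)$. Put $\omega=\omega_*+\omega_1\eta+\omega_2\eta^2$, and define $a^0,b^0$ by (b).

By (10), the pair $(w_i,\omega_i)$ enters the $\eta^i$-coefficient of $A-a^0$ through a nonzero constant multiple of $\omega_i+\nabla_{\omega_*}w_i$. By (8) and Lemma 2, we can choose these pairs successively so that $A-a^0=O(\eta^3)$. The $w_i$ are odd, $\pi$-periodic, and finite in all the norms $\|\cdot\|_{1,m}$. The chord hyperplanes are then within $O(\eta^3)$ of those defining $\Phi$, so $B-b^0=O(\eta^3)$. By regularity, these pointwise statements also hold in norm.

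Computing the distance of a chord from the origin to first order and comparing with (12) gives
$$-\sin\omega_*\,(\omega_1+\nabla_{\omega_*}w_1)+\frac{t_*}2\big(P(s+\omega_*)+P(s-\omega_*)\big)=\tau_1-\zeta\mu'_{\ell_0}(t_*)P(s).$$
Averaging over $s$ yields
$$\omega_1\sin\omega_*=T\big(g_\infty-\tfrac12g_{\ell_0}\big).$$
This is nonzero by (6), so $\eta$ is a smooth coordinate. This proves (a) and (b).

**Proof of (c).** The derivative $\Phi_v$ is the variation of $W_k$ with the hyperplanes held fixed. For $k=1$ this holds because $\partial_h(W_1+ha^0)=0$ where $W_0=a^0$.

The variation $u=P_\ell$ corresponds to a radial variation $P_\ell+\eta u_1+O(\eta^2)$ with $u_1$ smooth. Since $RP_\ell=0$, replacing $\psi(s)$ by $s$ costs only $O(\eta^2)$. Thus
$$L_kP_\ell=\Phi_v[P_\ell]+\eta Ru_1+O(\eta^2).$$
The range of $R$ has no $P_{\ell'}$-component. If $\ell'\ne\ell$, neither does $PP_\ell$, by Lemma 1. So (13) gives (c) with
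$$d_\ell=\mu_\ell'(t_*)\,T\,\big(\tfrac12g_{\ell_0}-g_\ell\big).$$
The lower bound follows from (6) and (8). ∎

## 6. Inverting the linearized operator

Let $\varepsilon>0$ be small and let $I_\varepsilon=[\omega_*+\varepsilon,\omega_*+2\varepsilon]$. On this interval $|\eta|\asymp\varepsilon$. Put
$$\Omega_0=\{\omega\in I_\varepsilon:\ |\sin j\omega|\ge\tfrac12c_0j^{-C_0-3}\text{ for all }j\ge1\}.$$
By (8), the $j$-th condition can fail only if $j\ge c\,\varepsilon^{-1/(C_0+1)}$. It fails on a set of measure $O(j^{-C_0-3})$. Hence $|\Omega_0|=\varepsilon-o(\varepsilon)$.

On $\Omega_0$, the functions $1/\sin j\omega$ and their Lipschitz constants are bounded by a polynomial in $j$, independently of $\varepsilon$.

For families indexed by a compact set $\Omega\subset\Omega_0$, use the submultiplicative norm
$$\|f\|^\Omega_{\sigma,m}=\sup_\omega\|f(\omega)\|_{\sigma,m}+\varepsilon\sup_{\omega\ne\omega'}\frac{\|f(\omega)-f(\omega')\|_{\sigma,m}}{|\omega-\omega'|}.$$
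We consider families $Z(\omega)$ satisfying
$$\|Z-Z^0\|_{\sigma,M}^\Omega\le\varepsilon^{3/2}. \tag{H}$$
For such a family, $\gamma-\gamma_\circ=O(\varepsilon)$ and $Z$ has Lipschitz constant $O(1)$.

**Convention.** An estimate with index $m$ is asserted for $M$ sufficiently large and $\varepsilon$ sufficiently small, depending on $m$. Its constant is independent of $\varepsilon,\sigma,\Omega$ and $Z$. Only finitely many indices will be used in the iteration.

**Lemma 4 (normal form).** *Under (H), there are operators $U,V=1+O(\varepsilon)$ in the operator norm of $|\cdot|_{\sigma,m}$, and a real number $\kappa=O(\varepsilon)$, such that*
$$UL_kV=R_k+\kappa R_{k+1}+\mathcal E,$$
*where $\mathcal E$ gains $\lambda+2$ with norm $O(\varepsilon)$. All these operators preserve $\pi$-periodicity. The number $\kappa$ is a Lipschitz function of $(\gamma,\omega)$, for $\omega\in\Omega_0$, with constant $O(1)$.*

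*Proof.* Write $\equiv$ for equality modulo operators that gain $\lambda+2$ with norm $O(\varepsilon)$. We use the identities
$$\sin js=\frac{\cos j\omega\cos js-\cos j(s+\omega)}{\sin j\omega},\qquad \cos js=\frac{\sin j(s+\omega)-\cos j\omega\sin js}{\sin j\omega}.$$
By the first, any periodic function can be written as $\alpha(s)+\beta(s+\omega)$ with $\alpha,\beta$ even. By the second, it can be written as its mean plus such a sum with $\alpha,\beta$ odd. Both decompositions lose a fixed number of derivatives and are Lipschitz in $\omega\in\Omega_0$.

Apply the even decomposition to $-\log p_0(s,s+\omega)$. Then the amplitude $e^{\alpha(s)}p_0e^{\beta(\phi)}-1$ is divisible by $Q$. By (9) and Lemma 2,
$$e^\alpha L_ke^\beta\equiv R_k+p\star R_{k+1}$$
for an amplitude $p=O(\varepsilon)$. Now apply the odd decomposition:
$$p(s,s+\omega)=\kappa+\alpha_1(s)+\beta_1(s+\omega).$$

Let $\Delta$ be the spherical Laplacian and let $Y=\sin s\,\partial_s$. Then
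$$YP_\ell=\frac{\ell(\ell+2\nu)}{2(\ell+\nu)}(P_{\ell+1}-P_{\ell-1}),\qquad Y^{\mathsf T}=-Y-(d-1)\cos s,$$
where transposes are taken in $L^2(S^{d-1})$. So $\mathcal I=\sin\omega\;Y(\Delta-1)^{-1}$ and $\mathcal I^{\mathsf T}$ both gain $1$. Differentiating kernels gives
$$(\Delta-1)R_{k+2}=\sin^2\!\omega\,R_k+c'R_{k+1}+c''R_{k+2},$$
$$YR_{k+2}=(t\cos s-\cos\phi)\star R_{k+1}+(k+2)\cos s\,R_{k+2},$$
with bounded scalars $c',c''$. Hence, modulo operators that gain $\lambda+2$,
$$\mathcal IR_k=\frac{t\cos s-\cos\phi}{\sin\omega}\star R_{k+1},\qquad R_k\mathcal I^{\mathsf T}=\frac{t\cos\phi-\cos s}{\sin\omega}\star R_{k+1}.$$
On $\phi=s+\omega$ these two amplitudes equal $\sin s$ and $-\sin\phi$. Set
$$U=\Big(1-\frac{\alpha_1}{\sin}\,\mathcal I\Big)e^\alpha,\qquad V=e^\beta\Big(1+\mathcal I^{\mathsf T}\frac{\beta_1}{\sin}\Big).$$
Then $UL_kV\equiv R_k+\tilde p\star R_{k+1}$, where $\tilde p=O(\varepsilon)$ and $\tilde p(s,s+\omega)=\kappa$. So $\tilde p-\kappa$ is divisible by $Q$, and (9) gives $(\tilde p-\kappa)\star R_{k+1}\equiv0$.

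The amplitudes $p_0$ and $p$ are invariant under $(s,\phi)\mapsto(s+\pi,\phi+\pi)$, which gives the assertion on periodicity. Every operation used to define $\kappa$ is Lipschitz with a finite loss of derivatives. ∎

Let $\Lambda_\ell=\mu_\ell(t)+\kappa\mu_\ell^{k+1}(t)$ be the eigenvalues of $R_k+\kappa R_{k+1}$.

**Lemma 5.** *There are constants $N_0,C_1$ such that, under (H), for $\ell\ge N_0$,*
$$\big|\{\omega\in\Omega:|\Lambda_\ell|<2\varepsilon\ell^{-\lambda-3/2}\}\big|\le C_1\varepsilon\ell^{-3/2}.$$

*Proof.* By (3), (4) and Lemma 4, the function $\ell^\lambda\Lambda_\ell/c(\omega)$ differs from $\cos((\ell+\nu)\omega-\lambda\pi/2)$ by a function of size $O(1/\ell)$ and Lipschitz constant $O(1)$.

For large $\ell$, the set in question therefore lies in the intervals where this cosine has modulus at most $1/2$. At most $C\ell$ of them meet $I_\varepsilon$. On each, the difference quotients of $\ell^\lambda\Lambda_\ell/c(\omega)$ have modulus at least $\ell/2$. So each contributes a set of diameter at most $C\varepsilon\ell^{-5/2}$. ∎

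Increase $N_0$ so that $C_1\sum_{\ell\ge N_0}\ell^{-3/2}\le1/4$, and fix it. Our nonresonance condition is
$$|\Lambda_\ell|\ge\varepsilon\ell^{-\lambda-3/2}\qquad(\ell\ge N_0,\ \omega\in\Omega). \tag{NR}$$

**Lemma 6.** *Under (H) and (NR), $L_k$ is invertible on even $\pi$-periodic functions with a finite loss of derivatives. For each $m$ there is $m'$ such that*
$$\|L_k^{-1}f\|^\Omega_{\sigma,m}\le C\varepsilon^{-1}\|f\|^\Omega_{\sigma,m'}.$$

*Proof.* Only even $\ell$ occur. Let $N\ge N_0$, and let $\Pi$ be the projection onto the $P_\ell$ with $\ell\in\mathcal N$ and $\ell<N$. We have $L_k=R+O(\varepsilon)$, with a finite loss of derivatives, and $\Pi R=R\Pi=0$. So Lemma 3(c) and (H) give
$$\Pi UL_kV\Pi=\Pi L_k\Pi+O_N(\varepsilon^2)=\operatorname{diag}(\eta d_\ell)+O_N(\varepsilon^{3/2}).$$

Let $\hat\Lambda$ be the diagonal operator with entries $\eta d_\ell$ on the range of $\Pi$, and $\Lambda_\ell$ elsewhere. For $\ell<N$ outside $\mathcal N$, we have $|\Lambda_\ell|\ge c_N>0$ when $\varepsilon$ is small. Write $UL_kV=\hat\Lambda(1+\mathcal T)$. In the operator norm of $|\cdot|_{\sigma,m}$, Lemma 4, (NR) and the lower bound on $d_\ell$ give
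$$\|(1-\Pi)\mathcal T\|\le CN^{-1/2}+C_N\varepsilon,\qquad \|\Pi\mathcal T\Pi\|\le C_N\varepsilon^{1/2},\qquad \|\Pi\mathcal T(1-\Pi)\|\le C,$$
where $C$ is independent of $N$.

The last block has square zero, so $1+\Pi\mathcal T(1-\Pi)$ has an inverse of norm at most $1+C$. Choose $N$ large and then $\varepsilon$ small. A Neumann series shows that $1+\mathcal T$ has a bounded inverse. Thus $L_k$ is injective, and
$$L_k^{-1}=V(1+\mathcal T)^{-1}\hat\Lambda^{-1}U=O(\varepsilon^{-1})$$
with a finite loss of derivatives.

Finally, the identity
$$L_k^{-1}(\omega)-L_k^{-1}(\omega')=L_k^{-1}(\omega)\big(L_k(\omega')-L_k(\omega)\big)L_k^{-1}(\omega')$$
and Lemma 2 bound the Lipschitz constant by $O(\varepsilon^{-2})$, again with finite loss. The weight $\varepsilon$ in the norm gives the claim. ∎

## 7. The iteration

**Lemma 7 (Newton step).** *There are $M$ and $C$ such that the following holds for small $\varepsilon$. Assume (H), (NR), and $\mathfrak e:=\|F(Z)\|^\Omega_{\sigma,M}\le\varepsilon^2$. Then there is a family $\dot Z$ with*
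$$\|\dot Z\|^\Omega_{\sigma,0}\le C\varepsilon^{-1}\mathfrak e,\qquad \|F(Z+\dot Z)\|^\Omega_{\sigma,0}\le C\varepsilon^{-2}\mathfrak e^2 .$$

*Proof.* We first solve the linearized equation while allowing $\omega$ to vary. Given an even $\pi$-periodic pair $f=(f_1,f_2)$, put
$$u=L_k^{-1}(f_2-qf_1),\qquad \Theta=(f_1-\mathcal Au)/A_\omega .$$
Solve $\nabla_\omega w+\vartheta=\Theta-\mathcal Cu$ for an odd $\pi$-periodic function $w$ and a scalar $\vartheta=\vartheta(f)$. Set $Sf=(u\mathbf n+w\gamma',0,0)$. By Lemma 6, the linear maps $S$ and $\vartheta$ are $O(\varepsilon^{-1})$ in the norms for families, with a finite loss of derivatives.

By (10) and (11),
$$F_ZSf+\vartheta(f)F_\omega=f+\operatorname{Err}(f),$$
where
$$\operatorname{Err}(f)=\tfrac12(w^++w^-)G_s+\big(0,(B_\omega-qA_\omega)\Theta\big).$$
Since $G_s=\partial_sF$, (11) shows that, for some fixed $m'$,
$$\|\operatorname{Err}(f)\|^\Omega_{\sigma,0}\le C\varepsilon^{-1}\mathfrak e\,\|f\|^\Omega_{\sigma,m'} .$$

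Next we replace the variation of $\omega$ by a motion along the approximate branch. Let
$$\Xi=F_\omega(Z,\omega)+F_Z(Z,\omega)\frac{dZ^0}{d\omega}.$$
At $Z=Z^0$ this is the total $\omega$-derivative of $F(Z^0(\omega),\omega)$. So Lemma 3(a), regularity and (H) give $\Xi=O(\varepsilon^{3/2})$ in any prescribed norm for families. Hence $\vartheta(\Xi)=O(\varepsilon^{1/2})$. Put
$$\vartheta_0=\frac{\vartheta(-F)}{1-\vartheta(\Xi)},\qquad f=-F+\vartheta_0\Xi,\qquad \dot Z=Sf-\vartheta_0\frac{dZ^0}{d\omega}.$$
Then $\vartheta(f)=\vartheta_0$, and therefore $F+F_Z\dot Z=\operatorname{Err}(f)$.

If $M$ is large enough, then $f=O(\mathfrak e)$ and $\dot Z=O(\varepsilon^{-1}\mathfrak e)$ in any prescribed norms for families. Use for $\dot Z$ an index at which $F$ is $C^3$ with values in $\|\cdot\|_{\sigma,0}$. Taylor's formula then bounds the nonlinear remainder by $C\varepsilon^{-2}\mathfrak e^2$. ∎

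Fix $M$ large enough for Lemmas 5 and 7 and for the Lipschitz bound on $\kappa$. Put $\sigma_n=\frac12(1+2^{-n})$, so that
$$\|f\|_{\sigma_{n+1},M}\le C2^{nM}\|f\|_{\sigma_n,0}. \tag{14}$$

Start with $Z_0=Z^0$ on $\Omega_0$. Suppose $Z_n$ satisfies (H) on $\Omega_n$ with $\sigma=\sigma_n$. Define the compact set
$$\Omega_{n+1}=\big\{\omega\in\Omega_n:\ |\Lambda_\ell(Z_n,\omega)|\ge(1+2^{-n})\varepsilon\ell^{-\lambda-3/2}\text{ for all }\ell\ge N_0\big\}.$$
On $\Omega_{n+1}$ put $Z_{n+1}=Z_n+\dot Z$, with $\dot Z$ from Lemma 7.

**Convergence.** Let $x_n=\varepsilon^{-2}\|F(Z_n)\|^{\Omega_n}_{\sigma_n,M}$. By Lemmas 3 and 7 and (14),
$$x_0\le C\varepsilon,\qquad x_{n+1}\le C2^{nM}x_n^2.$$
For small $\varepsilon$, induction gives $x_n\le2^{-(M+2)n}x_0$ and
$$\|Z_{n+1}-Z_n\|^{\Omega_{n+1}}_{\sigma_{n+1},M}\le C2^{nM}\varepsilon x_n\le C\varepsilon^24^{-n}. \tag{15}$$
Thus the hypotheses of Lemma 7 persist at every step. On $\Omega_\infty=\bigcap_n\Omega_n$, the iterates converge to a family $Z_\infty$ with
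$$F(Z_\infty(\omega),\omega)=0,\qquad \|Z_\infty-Z^0\|^{\Omega_\infty}_{1/2,M}\le C\varepsilon^2. \tag{16}$$

**Measure.** By Lemma 5, $|\Omega_0\setminus\Omega_1|\le\varepsilon/4$. For $n\ge1$, (3), (15) and Lemma 4 give
$$|\Lambda_\ell(Z_n,\omega)-\Lambda_\ell(Z_{n-1},\omega)|\le C\varepsilon^24^{-n}\ell^{-\lambda-1}.$$
So on $\Omega_n$, the condition defining $\Omega_{n+1}$ holds automatically unless $\ell^{1/2}\ge c\,2^n/\varepsilon$. Summing Lemma 5 over these $\ell$ gives $|\Omega_n\setminus\Omega_{n+1}|\le C\varepsilon^22^{-n}$. Therefore, for small $\varepsilon$,
$$|\Omega_\infty|\ge\varepsilon/2 .$$

## 8. Proofs of the theorems

For $\omega\in\Omega_\infty$ write $Z_\infty=(\gamma,a,b)$ and $K=K_\gamma$. By (16) and Lemma 3,
$$|\gamma(\phi)|=1+\eta P(\phi)+O(\varepsilon^2),\qquad |\eta|\asymp\varepsilon .$$
This function is not constant. Since $K$ is origin-symmetric, it is not a ball, and so it is admissible.

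The map $s\mapsto\psi(s)$ is a diffeomorphism of the circle. Hence the chord hyperplanes and their rotations about the axis realize every normal direction. On all of them $A=a$ and $B=b$.

**Proof of Theorem 1.** Take $k=1$. By symmetry, $\mathbf m$ lies in the meridian plane. By (1) it is orthogonal to $\xi'(s)$, hence parallel to $\xi(s)$. The centroid of $K$ is the origin. So $K$ floats in equilibrium in every orientation with density
$$\varrho(\omega)=a/\operatorname{vol}K_\gamma .$$

Along $Z^0$, the volume is $\operatorname{vol}\mathbb B+O(\eta^2)$, while $a^0=W_0(\mathbb B;t_*+\tau_1\eta)$ with $\tau_1\ne0$. The corresponding quotient therefore has nonzero $\omega$-derivative at $\omega_*$. By (16), $\varrho(\omega)$ differs from that quotient by a function with Lipschitz constant $O(\varepsilon)$.

Thus $\varrho$ is bi-Lipschitz on $\Omega_\infty$. Its image is a compact set of positive measure within $O(\varepsilon)$ of $W_0(\mathbb B;t_*)/\operatorname{vol}\mathbb B$. By Section 3, the available values of this number are dense in $(0,\frac12)$.

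Finally, passing to complementary half-spaces shows that a body floating in every orientation with density $\varrho$ also does so with density $1-\varrho$. ∎

**Proof of Theorem 2.** Take $k=-1$ for (a) and $k=0$ for (b). Then $W_k(K;\xi,a)=b$ for all unit vectors $\xi$. The function $r\mapsto r^{-d-k}W_k(\mathbb B;r)$ has negative derivative on $(0,1)$. So there is a unique $r=r(\omega)$ near $t_*$ with
$$r^{-d-k}W_k(\mathbb B;r)=a^{-d-k}b .$$
The admissible body $K'=(r/a)K$ is close to $\mathbb B$, so it contains $r\mathbb B$ in its interior. By homogeneity, $W_k(K';\xi,r)=W_k(\mathbb B;r)$ for all $\xi$.

Along $Z^0$ we have $r=t_*+\tau_1\eta$. As above, $\omega\mapsto r(\omega)$ is therefore bi-Lipschitz on $\Omega_\infty$. Its image is a compact set of positive measure within $O(\varepsilon)$ of $t_*$, and $t_*$ can be chosen in any interval. ∎

**Example.** For $d=3$ and $k=1$, the odd case of Lemma 1 applies with $p=7$, giving $\ell_0=4$ and $t_*=1/\sqrt7$. Here $T=\frac32t_*$, $g_4=\frac{162}{1001}$, and $g_\ell\ge g_\infty=\frac9{64}$, so all the requirements of Section 3 hold. Thus $\mathbb R^3$ contains convex bodies with radial function $1+\eta P_4+O(\eta^2)$ that float in every orientation, for a set of densities of positive measure accumulating at
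$$\frac12-\frac{5}{7\sqrt7}\approx0.230 .$$
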